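\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\divi}{div}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

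\begin{document}
\title[Quantization via differential operators and Fano type]{Quantization via differential operators and manifolds of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which compact K\"ahler manifolds $X$, with pre-quantum line bundle $L$, can be quantized by holomorphic differential operators acting on $\cH_k=H^0(X,L^k)$. Two global results hold in every dimension.
\begin{itemize}
\item If the quantizable functions are dense in $C^1(X)$, or if the real ones give a coordinate system near a single point, then $X$ is of Fano type. In particular $X$ is rationally connected, $-K_X$ is big, and the Cox ring of $X$ is finitely generated.
\item The same conclusion holds if, for all large $k$, a fixed positive proportion of the self-adjoint Berezin--Toeplitz operators on $\cH_k$ are holomorphic differential operators of order $O(k)$.
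\end{itemize}
The proofs are arithmetic. We reduce the operators of level $k$ modulo a prime comparable to $k$, use them to construct a Frobenius splitting, and lift the resulting anticanonical divisor to characteristic zero. We also prove a conjecture of Mallory: a $D$-simple affine variety of log canonical type is of klt type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background}

On $\C^n$, polynomials in $z$ and $\bar z$ act on the Bargmann--Fock space by holomorphic differential operators. This quantization has two virtues. The operators form an algebra in which Planck's constant is a number, and their classical limits approximate every smooth observable.

Now let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n\geq1$ with a pre-quantum line bundle $L$, and let $\cH_k=H^0(X,L^k)$. The Berezin--Toeplitz operator $T_{f,k}$ of a smooth function $f$ is multiplication by $f$ followed by orthogonal projection to $\cH_k$. Chan, Leung and Li \cite{CLL} introduced \emph{quantizable functions} as the analogue of polynomials on $X$. Chan, Leung, Li and Yau \cite{CLLY} showed that the Berezin--Toeplitz operators of quantizable functions are exactly those that are holomorphic differential operators. This recovers the first virtue of the flat picture. The second is a global matter:
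\begin{center}
\emph{Which K\"ahler manifolds have enough quantizable functions?}
\end{center}

Flag manifolds and toric manifolds do. Necessary conditions have been studied in commutative algebra, through the section ring $\bigoplus_k\cH_k$. Hsiao \cite{Hsiao} showed that $T_X$ is big if this ring is \emph{$D$-simple}, that is, simple as a module over its differential operators. Mallory \cite{Mallory} deduced that $X$ is then uniruled, and that it is Fano when $L$ is very ample and proportional to $K_X$. Bigness of $T_X$ cannot give much more than uniruledness, since ruled surfaces over curves of any genus can have big tangent bundle \cite{JKim}.

This paper gives a much stronger necessary condition, with no relation assumed between $L$ and $K_X$. Recall that $X$ is of \emph{Fano type} if there is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is Kawamata log terminal (klt) and $-(K_X+\Delta)$ is ample. Then $-K_X$ is big, $X$ is rationally connected \cite{Zhang} and hence simply connected, and its Cox ring is finitely generated \cite{BCHM}.

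\subsection*{Algebras of quantizable functions}

Let $\cQ(X)\subset C^\infty(X)$ be the algebra of classical limits of holomorphic differential operators on $L^k$ that depend polynomially on $k$ (Definition \ref{def:family}). It contains the classical limit of every formal quantizable function of \cite{CLL,CLLY}.

\begin{thm}[= Theorem \ref{thm:functions}]\label{intro:functions}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\cQ(X)$ is dense in $C^1(X)$.
\item[(b)] $\cQ(X)$ contains real functions $f_1,\dots,f_{2n}$ such that $df_1\wedge\dots\wedge df_{2n}$ is not identically zero.
\end{enumerate}
Then $X$ is of Fano type.
\end{thm}

Condition (b) asks only for position and momentum observables that are independent at one point.

\subsection*{Berezin--Toeplitz operators of a fixed level}

The second result assumes no relation between different levels. The self-adjoint operators on $\cH_k$ form a real vector space of dimension $(\dim\cH_k)^2$. For $C\geq1$, let $\mathcal S_k(C)$ be the subspace of those $T_{f,k}$, with $f$ real, that are restrictions of holomorphic differential operators on $L^k$ of order at most $Ck$.

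\begin{thm}[= Theorem \ref{thm:level}]\label{intro:level}
If
$$\liminf_{k\to\infty}\frac{\dim_\R\mathcal S_k(C)}{(\dim\cH_k)^2}>0$$
for some $C$, then $X$ is of Fano type. If $L$ is very ample, $\liminf$ may be replaced by $\limsup$.
\end{thm}

Every projective toric manifold satisfies the hypothesis of Theorem \ref{intro:level}, and those of Theorem \ref{intro:functions} for a suitable metric (Example \ref{eg:toric}). So ``Fano type'' cannot be improved to ``Fano'', or even to ``$-K_X$ nef''.

Both theorems follow from a statement that involves no metric. Let $\rho_k(N)$ be the rank of the bilinear form $\tr(PQ\,|\,\cH_k)$ on the space of holomorphic differential operators on $L^k$ of order at most $N$.

\begin{thm}[= Theorem \ref{thm:main}]\label{intro:main}
Let $L$ be very ample. If there are $C\geq 1$ and $\delta>0$ such that $\rho_k(Ck)\geq\delta k^{2n}$ for infinitely many $k$, then $X$ is of Fano type.
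\end{thm}

The proof takes Planck's constant $1/k$ comparable to $1/p$, for a prime $p$. Modulo $p$, an operator of order less than $p$ is an endomorphism of the Frobenius direct image $F_*L^k$, a bundle of rank $p^n$. A height estimate provides a prime for which the trace form keeps half of its rank. The bundle $F_*L^k$ must then have a direct summand of bounded rank. The trace of that summand splits Frobenius, with room to spare along a divisor of degree proportional to $p$. This uniform margin lets us return to characteristic zero.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}
\hline
Quantization at level $k$ & Geometry modulo $p\asymp k$\\
\hline
operators of order $O(k)$ & endomorphisms of $F_*L^k$\\
\hline
trace form of rank $\gtrsim k^{2n}$ & a summand of multiplicity $\gtrsim p^n$\\
\hline
\end{tabular}
\end{center}

\begin{rmk}
Several ingredients come from elsewhere. The link between differential operators and Frobenius splittings in a fixed characteristic is due to Smith \cite{Smith}. The link between splittings and Fano type is due to Schwede and Smith \cite{SS}. The choice of the prime follows the pattern of the determinant method \cite{HB}. Splitting by the trace of a summand of rank prime to $p$ is a standard device in modular representation theory. The lifting step uses Frobenius roots \cite{BMS} and a regularity argument of the kind found in \cite{Mustata}.
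\end{rmk}

\subsection*{$D$-simple singularities}

As a corollary of Theorem \ref{intro:main}, $X$ is of Fano type if the section ring of a very ample $L$ has positive differential signature in the sense of \cite{BJNB} (Corollary \ref{cor:signature}). Positive signature is a quantitative form of $D$-simplicity. The last result needs no quantitative hypothesis. It proves a conjecture of Mallory, recorded in \cite[\S1]{DKim}. A normal variety $V$ is of \emph{lc type} (resp.\ \emph{klt type}) if $(V,\Delta)$ is log canonical (resp.\ klt) for some effective $\Q$-divisor $\Delta$.

\begin{thm}[= Theorem \ref{thm:mallory}]\label{intro:mallory}
A $D$-simple normal complex affine variety of lc type is of klt type.
\end{thm}

\begin{rmk}
Theorems \ref{intro:functions}--\ref{intro:main} give a necessary condition, not a classification. A smooth cubic surface is Fano, but it has no nonzero symmetric tensor fields of positive degree \cite{Mallory}, so its only global differential operators are scalars. We do not know whether the bound on the order can be dropped from Theorem \ref{intro:level}, or the lc hypothesis from Theorem \ref{intro:mallory}.
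\end{rmk}

\subsection*{Notations}
\begin{itemize}
\item $\mu=\omega^n/\int_X\omega^n$, and $K=K_X$ is the canonical line bundle.
\item For a prime divisor $E$ on a smooth birational model $Y$ of a smooth variety $X$, the log discrepancy is $a(E)=1+\ord_EK_{Y/X}$.
\item Constants, including those implicit in $O(\cdot)$, never depend on $k$ or $p$.
\end{itemize}

\section{Quantizable functions and the trace form}

In this section we show that each hypothesis of Theorem \ref{intro:functions} forces the trace form to have large rank at infinitely many levels.

\subsection{Polynomial families of operators}

\begin{defn}\label{def:family}
A \emph{polynomial family of weight $m$} is a sequence $P=(P_k)_{k\geq0}$ of holomorphic differential operators on $L^k$ which, in local coordinates and a holomorphic frame $e$ of $L$, has the form
$$P_k=\sum_{|\alpha|+j\leq m}c_{\alpha,j}(z)\,k^j\partial^\alpha$$
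with holomorphic coefficients independent of $k$. Writing $|e|^2=\exp(-\varphi)$, its \emph{classical limit} is
$$f_P=\sum_{|\alpha|+j=m}c_{\alpha,j}\,(\partial\varphi)^\alpha .$$
The set of all classical limits is denoted by $\cQ(X)$.
\end{defn}

The function $f_P$ is globally defined. Indeed $f_P(x)=\lim_k k^{-m}(P_ke^k/e^k)(x)$ for any holomorphic frame with $\nabla e(x)=0$. Under composition, weights add and classical limits multiply. The family $(kP_k)$ has weight $m+1$ and the same classical limit as $P$. Hence $\cQ(X)$ is an algebra.

The family $(P_{rk})_k$ is a polynomial family for $L^r$ with classical limit $r^mf_P$. We may therefore assume in this section that $L$ is very ample.

\begin{rmk}
Let $f_0+\hbar f_1+\cdots$ be a formal quantizable function of order $m$. By \cite[\S\S3.1--3.2]{CLLY}, its operator at level $k$ is holomorphic and equals $f_0$ plus a finite sum of terms $k^{-l}\nabla_G$. Here $1\leq l\leq m$, and $\nabla_G$ is a covariant derivative of order at most $l$ along a tensor $G$ independent of $k$. Multiplying by $k^m$ gives a polynomial family with classical limit $f_0$. Thus $f_0\in\cQ(X)$.
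\end{rmk}

\subsection{Traces}

\begin{lem}\label{lem:trace}
There is $k_0$, depending only on $(X,L)$, with the following property. For every polynomial family $P$ of weight $m$, the function $k\mapsto\tr(P_k|\cH_k)$ agrees for $k\geq k_0$ with a polynomial of degree at most $m+n$. Its coefficient of $k^{m+n}$ is $\frac{(L^n)}{n!}\int_Xf_P\,d\mu$.
\end{lem}

\begin{proof}
Choose sections $x_0,\dots,x_n$ of $L$ without common zeros. Then $\bigoplus_k\cH_k$ is a finitely generated graded module over $S=\C[x_0,\dots,x_n]$. Commutation with $x_i$ lowers the weight, so $\bigoplus_kP_k$ is a differential operator of degree zero on this module.

Fix a finite graded free resolution of the module. Differential operators of order at most $m$ out of a free module are linear maps out of its module of $m$-jets, which is again free. They therefore lift along surjections. Step by step, $P$ lifts to a chain endomorphism of the resolution consisting of differential operators of degree zero.

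The trace on $\cH_k$ is the alternating sum of the traces on the degree $k$ parts of the resolution. For $|\alpha|=|\beta|$ and $d\geq0$, the trace of $x^\alpha\partial^\beta$ on $S_d$ is $0$ if $\alpha\neq\beta$, and is $\alpha!\binom{d+n}{n+|\alpha|}$ if $\alpha=\beta$. This proves polynomiality once $k$ exceeds the degrees of all generators in the resolution.

For the leading term, use a partition of unity and integrate the holomorphic derivatives by parts. They do not act on $\bar s$ for $s\in\cH_k$, so
$$k^{-m}\langle P_ks,s\rangle=\int_Xf^{(k)}|s|^2\,d\mu,$$
where $f^{(k)}$ is independent of $s$ and tends uniformly to $f_P$. Sum over an orthonormal basis $(s_i)$. Since $\sum_i|s_i|^2/\dim\cH_k$ tends uniformly to $1$ \cite{Zelditch}, the quotient $k^{-m}\tr P_k/\dim\cH_k$ tends to $\int f_P\,d\mu$.
\end{proof}

\subsection{The rank of the trace form}

\begin{prop}\label{prop:rank}
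Under hypothesis (a) or (b) of Theorem \ref{intro:functions}, there is $\delta>0$ such that $\rho_k(k)\geq\delta k^{2n}$ for infinitely many $k$.
\end{prop}

\begin{proof}
Put $\nu=\binom{m+2n}{2n}$. We claim that there is an integer $c$ such that, for every $m\geq1$, there are families $P_1,\dots,P_\nu$ and $Q_1,\dots,Q_\nu$ of weight $w=cm$ with
\begin{equation}\label{eq:gram}
\det\Big(\int_Xf_{P_i}f_{Q_j}\,d\mu\Big)\neq0 .
\end{equation}
In case (b), take $P_i=Q_i$, with classical limits the monomials of degree at most $m$ in $f_1,\dots,f_{2n}$. These are linearly independent real functions, so the matrix is positive definite. In case (a), the claim holds after a small change of the metric on $L$, by Lemma \ref{lem:approx}. This change does not affect $\rho_k$.

Consider the matrix $G(k)=\big(\tr(P_{i,k}Q_{j,k}\,|\,\cH_k)\big)$. By Lemma \ref{lem:trace} and \eqref{eq:gram}, for $k\geq k_0$ it is a polynomial matrix whose determinant has degree exactly $\nu(2w+n)$. If $\rk G(k)\leq\nu/2$, then $k$ is a root of $\det G$ of multiplicity at least $\nu/2$. At most $2(2w+n)$ integers $k\geq k_0$ have this property.

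So for large $m$ there is an integer $k$ with $w\leq k\leq5w+2n$ and $\rk G(k)>\nu/2$. The operators involved have order at most $w\leq k$, and $\nu\geq m^{2n}/(2n)!$.
\end{proof}

\section{Reduction modulo a prime comparable to the level}\label{sec:reduction}

In this section and the next, we assume the hypotheses of Theorem \ref{intro:main}. Our aim here is to find a prime $p=O(k)$ modulo which the trace form still has large rank.

\subsection{An arithmetic model}

Embed $X\subset\mathbb P^M$ by $L$. Choose coordinates $x_0,\dots,x_M$ such that $x_0,\dots,x_n$ have no common zero on $X$ and $H=X\cap\{x_0=0\}$ is smooth. Fix a monic Gr\"obner basis of the ideal of $X$, in degrees at most $d_0$. Fix positive integer weights on the variables for which its leading monomials are strictly heavier than its other monomials \cite[Ch.~1]{Sturmfels}.

Let $A\subset\C$ be a finitely generated ring containing the coefficients of this basis, and let $\mathcal R$ be the quotient of $A[x_0,\dots,x_M]$ by the basis. It is a free $A$-module on the standard monomials. After localizing $A$, we may assume the following.
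\begin{itemize}
\item The geometric fibres $X_\kappa$ of $\operatorname{Proj}\mathcal R$ over $\operatorname{Spec} A$ are smooth and connected, and the above properties of the coordinates hold on them.
\item There is $j_0\geq d_0$ such that $\mathcal R_j\otimes\kappa=H^0(X_\kappa,L^j)$ and $H^i(X_\kappa,L^j)=0$ for all $j\geq j_0$ and $i>0$.
\item $A$ is finite, free and \'etale over a ring $B=\Z[t_1,\dots,t_s][1/b_0]$.
\end{itemize}
For each prime $p$ not dividing $b_0$, choose a prime $\fp$ of $A$ over $pB$. Then $A_\fp$ is a discrete valuation ring with uniformizer $p$. Let $X_p$ be the fibre over an algebraic closure of its residue field.

Fix generators of the ring $A$. For $\eta\geq1$, say that $u\in A$ has \emph{size at most $\eta$} if it is an integer polynomial in these generators of degree at most $\eta$, whose coefficients have absolute values summing to at most $\exp\eta$. Sizes add under products. A sum of $r$ elements of size at most $\eta$ has size at most $\eta+\log r$.

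\begin{lem}\label{lem:size}
\begin{enumerate}
\item If $u\neq0$ has size at most $\eta$, then $\sum_p\ord_\fp(u)\log p=O(\eta)$.
\item The coordinates of a monomial of degree $j\geq1$ in the standard basis of $\mathcal R_j$ have size $O(j)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The generators act on the free $B$-module $A$ by fixed matrices. So the norm of $u$ is $b_0^{-i}U$, where $U\in\Z[t]$ is nonzero with coefficients bounded by $\exp(O(\eta))$. The norm lies in $uA$. Hence $\prod_pp^{\ord_\fp(u)}$ divides every coefficient of $U$.

(2) One reduction step writes a nonstandard monomial as a sum of boundedly many monomials of smaller weight, with coefficients of bounded size. By induction, the size of the coordinates is bounded by a constant times the weight, which is $O(j)$.
\end{proof}

By (1), a nonzero element of $A$ lies in only finitely many of the primes $\fp$. So any property that holds after a further localization of $A$ holds on $X_p$ for all large $p$.

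\subsection{Differential operators as solutions of a linear system}

Let $k\geq j_0$ and $N\geq1$. Put $\Pi=x_0x_1\cdots x_n$ and $N'=(n+1)N$. For a geometric fibre $X_\kappa$, write $R=\mathcal R\otimes\kappa$. The unknowns are linear maps
$$T:R_{k+N'}\to R_{k+2N'},\qquad T_i:R_{k+N}\to R_{k+2N}\ \ (0\leq i\leq n),\qquad T_*:R_k\to R_k .$$
For $\gamma\in\Z_{\geq0}^M$ write $x^\gamma=x_1^{\gamma_1}\cdots x_M^{\gamma_M}$. The equations are
\begin{align}
\sum_{\gamma\leq\beta}(-1)^{|\gamma|}\binom\beta\gamma x^{\beta-\gamma}x_0^{|\gamma|}\,T\big(x^\gamma x_0^{N+1-|\gamma|}u\big)&=0\qquad(|\beta|=N+1),\label{eq:E1}\\
x_i^{2N}\,T\big((\Pi/x_i)^Nu\big)&=\Pi^{2N}T_i(u),\label{eq:E2}\\
T(\Pi^Nu)&=\Pi^{2N}T_*(u),\label{eq:E3}
\end{align}
where in each line $u$ runs over the monomials of the appropriate degree.

\begin{lem}\label{lem:system}
An endomorphism of $R_k$ is the component $T_*$ of a solution if and only if it is induced by a differential operator of order at most $N$ on $L^k$ over $X_\kappa$.
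\end{lem}

\begin{proof}
Given an operator $P$, put $T(u)=\Pi^{2N}P(\Pi^{-N}u)$, $T_i(u)=x_i^{2N}P(x_i^{-N}u)$ and $T_*=P$. These are regular sections, because $P$ raises the order of a pole by at most $N$. Equations \eqref{eq:E2} and \eqref{eq:E3} are clear. Equation \eqref{eq:E1} says that the $(N+1)$-fold commutators of $T$ with the functions $z_i=x_i/x_0$ vanish.

Conversely, take a solution, and let $U_i=\{x_i\neq0\}\subset X_\kappa$. Setting $x_0=1$, view $T$ as a map from polynomials in $z$ of degree at most $k+N'$ to $\cO(U_0)$. There is a unique differential operator $\widetilde T:\kappa[z]\to\cO(U_0)$ of order at most $N$ that agrees with $T$ in degrees at most $N$. Both maps satisfy \eqref{eq:E1}, which determines the value on a monomial of degree greater than $N$ from values in lower degree. So they agree in all degrees up to $k+N'$.

Let $q$ be a dehomogenized element of the Gr\"obner basis. Since $N+d_0\leq k+N'$, the operator $\widetilde T\circ q$ vanishes in degrees at most $N$. It is therefore zero, and $\widetilde T$ descends to $\cO(U_0)$.

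Thus $P=\Pi^{-2N}\widetilde T\,\Pi^N$ is a rational differential operator on $L^k$ of order at most $N$. By \eqref{eq:E2}, it sends $x_i^{-N}R_{k+N}$ to sections that are regular on $U_i$. The space $x_i^{-N}R_{k+N}$ generates the $N$-jets of $L^k$ on $U_i$, so $P$ is regular there. The sets $U_0,\dots,U_n$ cover $X_\kappa$. By \eqref{eq:E3}, $P$ induces $T_*$.
\end{proof}

\subsection{The choice of the prime}

\begin{prop}\label{prop:prime}
There is a constant $C'$ with the following property. Let $k$ be large, let $N=\lfloor Ck\rfloor$, and suppose $\rho_k(N)\geq\delta k^{2n}$. Then there is a prime $p$ with $N<p\leq C'k$ such that, on $X_p$, the trace form on operators of order at most $N$ on $L^k$ has rank at least $\frac\delta2k^{2n}$.
\end{prop}

\begin{proof}
Write the unknown maps as matrices in the standard bases. There are $O(k^{2n})$ unknown entries. Equations \eqref{eq:E1}--\eqref{eq:E3} are given by a matrix $\Lambda$ over $A$, whose entries have size $O(k)$ by Lemma \ref{lem:size}(2). Let $\Theta$ be the matrix of the symmetric form $\tr(T_*T'_*)$ on the space of unknowns. Its entries are $0$ or $1$. Put
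$$\mathcal M=\begin{pmatrix}\Theta&\Lambda^{t}\\ \Lambda&0\end{pmatrix}.$$
Over any field,
\begin{equation}\label{eq:border}
\rk\mathcal M=2\rk\Lambda+\rk\big(\Theta|_{\ker\Lambda}\big).
\end{equation}
By Lemma \ref{lem:system}, the last term is the rank of the trace form on the corresponding fibre. Over $\C$ it equals $\rho_k(N)$, since holomorphic differential operators on $X$ are algebraic.

By \eqref{eq:border}, the rank of $\mathcal M$ over $\C$ is $O(k^{2n})$. Let $u$ be a nonzero minor of that order. It has size $O(k^{2n+1})$.

Call $p$ \emph{bad} if the rank of $\mathcal M$ drops by more than $\frac\delta2k^{2n}$ modulo $\fp$. For a bad prime, the Smith normal form over $A_\fp$ gives $\ord_\fp(u)\geq\frac\delta2k^{2n}$. Lemma \ref{lem:size}(1) then yields
$$\sum_{p\text{ bad}}\log p=O(k).$$
By Chebyshev's estimate, for a large enough constant $C'$ the interval $(N,C'k]$ contains a prime that is not bad. The rank of $\Lambda$ cannot increase modulo $\fp$, so \eqref{eq:border} gives the result.
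\end{proof}

\section{From differential operators to Frobenius splittings}

In this section we turn the operators on $X_p$ into an anticanonical divisor with mild singularities. We write $F$ for the absolute Frobenius morphism. The ground field is algebraically closed, so twisting scalars by Frobenius changes no dimension.

\subsection{A summand of bounded rank}

\begin{lem}\label{lem:summand}
There is $\delta_1>0$ such that, for $k$ and $p$ as in Proposition \ref{prop:prime}, the bundle $F_*L^k$ on $X_p$ has a direct summand $\mathcal V^{\oplus e}$ with $e\geq\delta_1p^n$ and $1\leq\rk\mathcal V\leq1/\delta_1$.
\end{lem}

\begin{proof}
An operator $P$ of order less than $p$ commutes with $p$-th powers, because $[g^p,P]=\operatorname{ad}(g)^pP=0$. It is therefore an endomorphism of $F_*L^k$.

Decompose $F_*L^k=\bigoplus_i\mathcal V_i^{\oplus e_i}$ into pairwise non-isomorphic indecomposable bundles. The quotient of $\End(F_*L^k)$ by its radical is a product of matrix algebras of sizes $e_i$. The trace form on $H^0(F_*L^k)=H^0(L^k)$ factors through this quotient. Since $\sum_ie_i\rk\mathcal V_i=p^n$, we get
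$$\tfrac\delta2(p/C')^{2n}\leq\tfrac\delta2k^{2n}\leq\sum_ie_i^2\leq p^n\max_ie_i .$$
Take $\delta_1=\frac\delta2(C')^{-2n}$ and a summand of largest multiplicity.
\end{proof}

\subsection{A splitting with a uniform margin}

\begin{prop}\label{prop:split}
There is $\varepsilon>0$ such that the following holds for infinitely many primes $p$, with $j=\lfloor\varepsilon p\rfloor$. There is a nonzero section $f\in H^0(X_p,K^{1-p}\otimes L^{-j})$ satisfying
\begin{equation}\label{eq:lc}
\ord_E(f)\leq(p-1)\,a(E)
\end{equation}
for every prime divisor $E$ on a smooth birational model of $X_p$.
\end{prop}

\begin{proof}
Take $k$, $p$, $\mathcal V$, $e$ as in Lemma \ref{lem:summand}, and put $r=\rk\mathcal V$. We have $k<p$, and $r<p$ once $p$ is large.

For $1\leq i\leq n$,
$$H^i(F_*L^k\otimes L^{n-i})=H^i(L^{k+p(n-i)})=0 .$$
By Castelnuovo--Mumford regularity, $F_*L^k\otimes L^n$ is globally generated, and so is its summand $\mathcal V\otimes L^n$. Choose $r$ sections of $\mathcal V\otimes L^n$ that form a basis at the generic point of each component of $H$.

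The summand $\mathcal V^{\oplus e}$ gives an $e$-dimensional space of maps $\iota:\mathcal V\to F_*L^k$, each nonzero member of which is a split injection. A map $\iota$ sends the chosen sections to $r$ sections of $L^{k+np}$. For $j\leq p$, requiring all of them to be divisible by $x_0^j$ imposes at most
$$r\big(h^0(L^{k+np})-h^0(L^{k+np-j})\big)\leq C''rjp^{n-1}$$
linear conditions. Here $C''$ depends only on the Hilbert polynomial.

Choose $\varepsilon\in(0,1)$ with $C''\varepsilon<\delta_1^2$. Then there are fewer than $e$ conditions, and some nonzero $\iota$ satisfies them. The adjoint map $F^*\mathcal V\to L^k$ vanishes to order $j$ along $H$. Hence $\iota=x_0^j\circ\iota'$ for a map $\iota':\mathcal V\to F_*L^{k-j}$.

Let $\pi:F_*L^k\to\mathcal V$ be a retraction of $\iota$. A local section $u$ of $L^j$ defines a map $F_*L^{k-j}\to F_*L^k$ by multiplication. Set
$$\phi:F_*L^j\to\cO,\qquad\phi(u)=\tfrac1r\tr_{\mathcal V}(\pi\circ u\circ\iota').$$
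This map is $\cO$-linear, and $\phi(x_0^j)=1$. By duality for $F$,
$$\Hom(F_*L^j,\cO)=H^0(K^{1-p}\otimes L^{-j}).$$
Let $f$ correspond to $\phi$. Then $fx_0^j$ corresponds to the map $\psi=\phi(x_0^j\,\cdot\,):F_*\cO\to\cO$, and $\psi(1)=1$.

The inequality \eqref{eq:lc} is the standard fact that split pairs are log canonical \cite{HW}; here is the argument. On a model $Y$ containing $E$, the map $\psi$ corresponds to a rational section of $K_Y^{1-p}$. Its order along $E$ is
$$\ord_E(fx_0^j)-(p-1)(a(E)-1).$$
If \eqref{eq:lc} failed, this order would be at least $p$. Then $\psi$ would map the local ring of $E$ into its maximal ideal, contradicting $\psi(1)=1$.
\end{proof}

\section{Proofs of the global results}

In this section we return to characteristic zero and deduce the theorems on quantization.

\subsection{Lifting the anticanonical divisor}

The section in Proposition \ref{prop:split} belongs to a line bundle that varies with $p$, and it need not lift. The margin $\varepsilon$ allows us to replace it by sections of a fixed line bundle.

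\begin{thm}\label{thm:main}
Let $L$ be very ample. If there are $C\geq1$ and $\delta>0$ such that $\rho_k(Ck)\geq\delta k^{2n}$ for infinitely many $k$, then $X$ is of Fano type.
\end{thm}

\begin{proof}
Let $\varepsilon$ be as in Proposition \ref{prop:split}. Fix $b\geq1$ such that $K^{-2}\otimes L^{b-1}$ is globally generated on $X$. Then fix an integer $l\geq2(b+n+1)/\varepsilon$, and put
$$\mathcal G=K^{-l-1}\otimes L^{-1}.$$
These choices do not depend on $p$. Let $p$ be a large prime as in Proposition \ref{prop:split}, with its section $f$ and with $j\geq\varepsilon p/2$.

Put $\mathcal N=K^{-l}\otimes L^{-b}$. On $X_p$, compose multiplication by $f^l$ with the trace map of Frobenius:
\begin{equation}\label{eq:root}
F_*\big(K^{1-l}\otimes L^{lj-pb}\big)\xrightarrow{\ f^l\ }F_*(K\otimes\mathcal N^p)\xrightarrow{\ \Tr\ }K\otimes\mathcal N .
\end{equation}
The image is $\mathfrak c\otimes K\otimes\mathcal N$ for an ideal sheaf $\mathfrak c$. Locally, write $f^l=\sum_\alpha c_\alpha^pv_\alpha$ in a basis $(v_\alpha)$ of $F_*\cO$. Then $\mathfrak c$ is generated by the $c_\alpha$. So $\mathfrak c\neq0$, and \eqref{eq:lc} gives
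\begin{equation}\label{eq:order}
\ord_E(\mathfrak c)\leq\tfrac lp\ord_E(f)\leq l\,a(E).
\end{equation}

For $1\leq i\leq n$ we have $lj-pb-pi\geq p$. Serre vanishing for the fixed sheaf $K^{1-l}$ over $A$ gives
$$H^i\big(X_p,K^{1-l}\otimes L^{lj-pb-pi}\big)=0$$
for large $p$. Thus the source of \eqref{eq:root} is $0$-regular, and its image is globally generated. Tensoring with $K^{-2}\otimes L^{b-1}$ shows that $\mathfrak c\otimes\mathcal G$ is globally generated. In particular, the base ideal of $|\mathcal G|$ on $X_p$ contains $\mathfrak c$.

For large $p$, the formation of $H^0(\mathcal G)$ commutes with reduction. So $|\mathcal G|$ is nonempty on $X$, and its base ideal $\mathfrak b$ reduces to the base ideal on $X_p$. Take a log resolution $Y\to X$ of $\mathfrak b$, defined over the fraction field of $A$. Let $E_i$ be the exceptional divisors together with the components of the divisor of $\mathfrak b\cO_Y$. For large $p$, this resolution reduces to one over $X_p$, with the same orders and log discrepancies. By \eqref{eq:order},
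$$\ord_{E_i}(\mathfrak b)\leq l\,a(E_i)<(l+1)\,a(E_i)\qquad\text{for all }i.$$

Let $D$ be a general member of $|\mathcal G|$, and put $\Delta=D/(l+1)$. By Bertini's theorem, the moving part of $D$ on $Y$ is smooth and transverse to $\sum E_i$. Hence $(X,\Delta)$ is klt. Finally, $-(K_X+\Delta)\sim_\Q L/(l+1)$ is ample.
\end{proof}

\subsection{Consequences for quantization}

\begin{thm}\label{thm:functions}
Under hypothesis (a) or (b) of Theorem \ref{intro:functions}, $X$ is of Fano type.
\end{thm}

\begin{proof}
Replace $L$ by a very ample power. Then apply Proposition \ref{prop:rank} and Theorem \ref{thm:main}.
\end{proof}

\begin{thm}\label{thm:level}
Suppose that $\dim_\R\mathcal S_k(C)\geq\delta(\dim\cH_k)^2$ for some $\delta>0$ and all large $k$. Then $X$ is of Fano type. If $L$ is very ample, it suffices that this holds for infinitely many $k$.
\end{thm}

\begin{proof}
The trace form is positive definite on self-adjoint operators. So $\rho_k(Ck)\geq\dim_\R\mathcal S_k(C)$. Apply Theorem \ref{thm:main} to $L$, or to a very ample power of $L$.
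\end{proof}

Let $R=\bigoplus_k\cH_k$, with irrelevant ideal $\fm$. Following \cite{BJNB}, let $\fm^{\langle N\rangle}$ be the ideal of elements sent into $\fm$ by all differential operators on $R$ of order less than $N$. The ring $R$ has \emph{positive differential signature} if
$$\limsup_N N^{-n-1}\dim R/\fm^{\langle N\rangle}>0 .$$

\begin{cor}\label{cor:signature}
If $L$ is very ample and $R$ has positive differential signature, then $X$ is of Fano type.
\end{cor}

\begin{proof}
Since $\fm^N\subset\fm^{\langle N\rangle}$, the graded algebra $R/\fm^{\langle N\rangle}$ lives in degrees $O(N)$. The degrees below $\eta N$ contribute at most $O(\eta^{n+1}N^{n+1})$ to its dimension. So for a small fixed $\eta>0$ and infinitely many $N$, there is $k$ with $\eta N\leq k=O(N)$ such that the degree $k$ part has dimension $\nu\geq\eta' k^n$. Here $\eta'>0$ is fixed.

Hence there are $s_1,\dots,s_\nu\in\cH_k$ and operators $P_1,\dots,P_\nu$ on $R$, of degree $-k$ and order less than $N$, with $P_is_j=\delta_{ij}$. Each $P_i$ localizes to a differential operator $L^k\to\cO_X$. The operators $s_i\circ P_j$ are matrix units on $\cH_k$, so $\rho_k(k/\eta)\geq\nu^2$. Apply Theorem \ref{thm:main}.
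\end{proof}

\begin{eg}\label{eg:toric}
Let $X$ be a projective toric manifold with Cox coordinates $z_1,\dots,z_q$. The monomials of class $L^k$ form a basis of $\cH_k$. For two such monomials $z^\alpha$ and $z^\beta$, the operator $z^\alpha\partial^\beta$ descends to $L^k$ and has order $O(k)$. It sends $z^\beta$ to $\beta!\,z^\alpha$ and kills the other basis elements. So every operator on $\cH_k$ is a holomorphic differential operator of order $O(k)$.

If $z^\alpha$ and $z^\beta$ have the same class, then $z^\alpha\partial^\beta$ defines a polynomial family. For the K\"ahler quotient metric, its classical limit is the function $z^\alpha\bar z^\beta$ on the level set of the moment map. The span of these functions is an algebra closed under conjugation that separates points and tangent vectors. Thus (a) and (b) both hold. This applies to every Hirzebruch surface $\mathbb F_d$, although $-K$ is not nef for $d\geq3$.
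\end{eg}

\section{$D$-simple singularities of log canonical type}

In this section we prove Theorem \ref{intro:mallory}. Smith \cite{Smith} proved its analogue in characteristic $p$ by composing a Frobenius splitting with a differential operator. We replace the splitting by a logarithmic volume form, and the Cartier operator by the residue.

\begin{thm}\label{thm:mallory}
Let $V$ be a normal complex affine variety of lc type. If $\cO(V)$ is a simple module over its ring of differential operators, then $V$ is of klt type.
\end{thm}

\begin{proof}
\emph{Step 1: a logarithmic form.} Let $(V,\Delta)$ be log canonical, with $N(K_V+\Delta)$ Cartier and $N\geq2$. Add to $\Delta$ one $N$-th of a general member of the base point free system $|-N(K_V+\Delta)|$. The pair remains log canonical, and there is now a rational $N$-canonical form $\tau$ with $\divi\tau=-N\Delta$ on $V$.

Embed $V$ in an affine space, and take a log resolution $Y$ of its projective closure, of $\Delta$ and of the part at infinity. Divide $\tau$ by a general polynomial of large degree, and enlarge $\Delta$ accordingly. Then the divisor of $\tau$ on $Y$ has simple normal crossing support and coefficients at least $-N$, including at infinity. Therefore
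$$a_\Delta(E):=1+\tfrac1N\ord_E\tau\geq0$$
for every divisor $E$ over $Y$. For $E$ with centre on $V$, this number is the log discrepancy with respect to $(V,\Delta)$.

Let $\sigma=\tau^{1/N}$. It is a rational top form over a finite extension of $\C(V)$. If $E'$ is a divisor of this extension lying over $E$ with ramification index $e$, then
$$1+\ord_{E'}\sigma=e\,a_\Delta(E).$$
So $\sigma$ has logarithmic poles on any smooth projective model on which its poles have normal crossings. It has a pole along $E'$ exactly when $a_\Delta(E)=0$.

\emph{Step 2: the adjoint operator.} Choose $0\neq g\in\cO(V)$ vanishing on $\operatorname{Supp}\Delta\cup\operatorname{Sing}V$. By simplicity, there is a differential operator $P$ with $Pg=1$. Let $P^*$ be its formal adjoint on top forms, and put $h=P^*\sigma/\sigma$.

In local coordinates, write $\sigma=u^{1/N}dz$ and $P=\sum c_\alpha\partial^\alpha$. Then
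$$h=u^{-1/N}\sum_\alpha(-\partial)^\alpha\big(c_\alpha u^{1/N}\big).$$
So $h\in\C(V)$, and its polar divisor on $V$ is supported in $\operatorname{Supp}\Delta$. Integration by parts gives
\begin{equation}\label{eq:parts}
gh\,\sigma-\sigma=g\,P^*\sigma-(Pg)\,\sigma=d\beta
\end{equation}
for a rational form $\beta$ over the extension field.

Let $a_\Delta(E)=0$. We claim that $\ord_E(gh)\leq0$; in particular $h\neq0$ if such an $E$ exists. Suppose not, and take $E'$ over $E$ on a model as in Step 1. Then $gh\,\sigma$ is regular at the generic point of $E'$. Taking residues in \eqref{eq:parts}, the class of $\operatorname{Res}_{E'}\sigma$ vanishes in the cohomology of a dense Zariski open subset of $E'$.

But $\operatorname{Res}_{E'}\sigma$ is a nonzero top form with logarithmic poles on the projective manifold $E'$. It stays logarithmic on any normal crossing compactification of that open subset. Global logarithmic forms inject into cohomology \cite[Corollaries 3.2.13--3.2.14]{Deligne}. This contradiction proves the claim.

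\emph{Step 3: the new boundary.} If $(V,\Delta)$ is klt, there is nothing to prove. Otherwise $h\neq0$. For small rational $t>0$, the divisor
$$\Delta_t=\Delta+t\divi(h)$$
is effective, and $K_V+\Delta_t$ is $\Q$-Cartier. Take a log resolution of $V$, $\Delta$ and $\divi(h)$. Consider the finitely many divisors $E$ on it that are exceptional or lie over these supports. Their log discrepancies for $\Delta_t$ are $a_\Delta(E)-t\ord_E(h)$.

If $a_\Delta(E)>0$, this is positive for small $t$. If $a_\Delta(E)=0$, the centre of $E$ lies in $\operatorname{Supp}\Delta\cup\operatorname{Sing}V$. Then Step 2 gives $\ord_E(h)\leq-\ord_E(g)<0$, so the log discrepancy is again positive. Thus $(V,\Delta_t)$ is klt.
\end{proof}

\appendix

\section{Dense algebras and the classical trace form}

In this appendix we prove the claim used in case (a) of Proposition \ref{prop:rank}. Density makes the pairing $\int fg\,d\mu$ nondegenerate. We need a version with linear control of the weights.

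\begin{lem}\label{lem:approx}
Suppose that $\cQ(X)$ is dense in $C^1(X)$. After a small change of the metric on $L$, there are $f_1,\dots,f_q\in\cQ(X)$ and an integer $c$ with the following property. For every $m\geq1$ and every nonzero polynomial $u$ in $2n$ variables of degree at most $m$, there is a polynomial $v$ in $q$ variables of degree at most $cm$ such that
$$\int_Xu(f_1,\dots,f_{2n})\,v(f_1,\dots,f_q)\,d\mu\neq0 .$$
\end{lem}

\begin{proof}
Choose $\Phi=(f_1,\dots,f_q)$ in $\cQ(X)^q$, close in $C^1$ to an embedding of $X$ in $\R^q$. Replace the metric on $L$ by a $C^2$-close real-analytic one, keeping the same operators. Their classical limits become real-analytic and change little in $C^1$. We may thus assume that $\operatorname{Re}\Phi$ is an embedding and that
$$|\operatorname{Im}\Phi(x)-\operatorname{Im}\Phi(y)|\leq\tfrac12|\operatorname{Re}\Phi(x)-\operatorname{Re}\Phi(y)|\qquad(x,y\in X).$$
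Then $Z=\Phi(X)$ is a compact totally real analytic submanifold of $\C^q$. After reordering, $\Phi'=(f_1,\dots,f_{2n})$ has $\C$-linearly independent differentials at some point.

The set $Z$ is polynomially convex, by the argument of \cite{HoW}. By Kirszbraun's theorem, it lies in the graph of a $\frac12$-Lipschitz map $\psi:\R^q\to\R^q$. Given $\zeta\notin Z$, put $\zeta'=\operatorname{Re}\zeta+i\psi(\operatorname{Re}\zeta)$. The entire function $\exp(-\sum_j(w_j-\zeta'_j)^2)$ has larger modulus at $\zeta$ than anywhere on $Z$.

Let $\|u\|$ be the sum of the absolute values of the coefficients of $u$. Near the chosen point, $\Phi'$ extends to a biholomorphism from a ball $\mathcal B$ in the complexification of $X$ onto an open subset of $\C^{2n}$. Let $\mathcal B'$ be a smaller concentric ball. The holomorphic function $g=u\circ\Phi'$ satisfies
$$\sup_{\mathcal B}|g|\leq C_1^m\|u\|,\qquad\|u\|\leq C_1^m\sup_{\mathcal B'}|g|,$$
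the second inequality by Cauchy's estimates. Propagation of smallness from the real points of $\mathcal B$ gives
$$\sup_{\mathcal B'}|g|\leq C_2\,\|g\|_{L^2(\mu)}^{\theta}\,\big(\sup_{\mathcal B}|g|\big)^{1-\theta}$$
for a fixed $\theta\in(0,1)$. Combining these,
\begin{equation}\label{eq:lower}
\|u\circ\Phi'\|_{L^2(\mu)}\geq C_3^{-m}\|u\| .
\end{equation}

The functions $\bar f_1,\dots,\bar f_{2n}$, viewed on $Z$, extend to bounded holomorphic functions on a neighbourhood $U$ of $Z$. So $\overline{u\circ\Phi'}$ extends to $U$, with supremum at most $C_4^m\|u\|$.

The Bernstein--Walsh--Siciak theorem \cite{Siciak} provides constants $C_5$ and $\vartheta<1$ with the following property. Every bounded holomorphic function $\chi$ on $U$ is approximated on $Z$, within $C_5\vartheta^d\sup_U|\chi|$, by a polynomial of degree at most $d$. Let $v$ be such an approximation to the extension of $\overline{u\circ\Phi'}$, with $d=cm$. Then
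$$\Big|\int_X(u\circ\Phi')(v\circ\Phi)\,d\mu-\|u\circ\Phi'\|_{L^2(\mu)}^2\Big|\leq C_6^m\vartheta^{cm}\|u\|^2 .$$
For $c$ large, the right side is less than $C_3^{-2m}\|u\|^2$. By \eqref{eq:lower}, the integral is nonzero.
\end{proof}

The pairing in the lemma therefore has rank $\binom{m+2n}{2n}$. Every monomial of degree at most $cm$ in the $f_i$ is the classical limit of a family of one common weight $c'm$, for a fixed integer $c'$. This gives \eqref{eq:gram}.

\end{document}
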